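\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ACWO}{\mathsf{AC}_{\mathsf{WO}}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\FA}{\mathsf{FA}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\Col}{Col}
\newcommand{\forces}{\mathrel{\Vdash}}
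\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\power}{\mathcal P}
\newcommand{\tup}[1]{\langle#1\rangle}

\title{Martin's Maximum and the Axiom of Choice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E25, 03E57; Secondary 03E35, 03E55}
\keywords{Axiom of Choice, Martin's Maximum, PFA, symmetric extensions, Kunen inconsistency}

\begin{document}
\begin{abstract}
We show that neither the Proper Forcing Axiom nor Martin's Maximum$^{++}$ implies the Axiom of Choice, assuming only that the axiom in question is consistent with $\ZFC$. This answers a question of Asper\'o and Karagila. Without choice, however, $\PFA$ and $\MM$ are very different. $\PFA$ is compatible with a failure of choice for $\aleph_2$ many subsets of $\power(\omega_2)$. In contrast, $\MM$ implies that $\lambda^\omega$ can be well-ordered for every ordinal $\lambda$, and that every well-ordered family of non-empty sets of sets of ordinals has a choice function. In particular, $\ZF+\MM$ proves that all successor cardinals are regular, and it proves Kunen's theorem that there is no non-trivial elementary embedding of $V_{\lambda+2}$ into itself.
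\end{abstract}
\maketitle

\section{Introduction}
A forcing axiom asserts the existence of filters which we have no means of defining, so it is a choice principle of sorts. It is natural to ask how much of the Axiom of Choice it contains. Asper\'o and Karagila \cite{AK} took up this problem for the Proper Forcing Axiom. They proved in $\ZF$ that $\PFA$ implies $\DC_{\omega_1}$ and that it provides a well-ordering of $\power(\omega_1)$ of length $\omega_2$. They asked whether it implies $\AC$, and could rule this out only from a Reinhardt cardinal with a supercompact cardinal below it.

Since only $\aleph_1$ dense sets are ever met, one would expect the influence of a forcing axiom to stop at about $\aleph_1$ many choices. For $\PFA$ we confirm this expectation. For Martin's Maximum it is wrong: $\MM$ does not imply $\AC$, but it does produce choice functions for arbitrarily long families of sets of arbitrarily high rank.

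\begin{theoremA}
\leavevmode
\begin{enumerate}
\item If $\ZFC+\PFA$ is consistent, then so is $\ZF+\PFA$ together with an $\omega_2$-sequence of non-empty subsets of $\power(\omega_2)$ which has no choice function.
\item If $\ZFC+\MM^{++}$ is consistent, then so is $\ZF+\MM^{++}+{}$``$\power(\omega_2)$ cannot be well-ordered''. The same holds for $\MM$.
\end{enumerate}
\end{theoremA}

\begin{theoremB}[$\ZF+\MM$]
Let $\lambda$ be an infinite ordinal.
\begin{enumerate}
\item $\lambda^\omega$ can be well-ordered.
\item For every $n<\omega$, every well-ordered family of non-empty subsets of $\power^n(\lambda)$ has a choice function.
\item $\lambda^+$ is regular and not measurable.
\item There is no non-trivial elementary embedding $j\colon V_{\lambda+2}\to V_{\lambda+2}$.
\end{enumerate}
\end{theoremB}

So $\MM$ refutes Reinhardt cardinals, although $\PFA$ can be forced below one \cite[\S6]{AK}. Clause (4) needs more than dependent choices: by Schlutzenberg \cite{Schlutzenberg}, such an embedding is consistent with $\ZF+\DC_\lambda$, relative to $I_0$.

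The two parts of the paper prove these two theorems, and both turn on the same issue. Having forced with $\PP$, can we go on to force the Axiom of Choice without destroying stationary sets?

In the first part we show that if we can, then the forcing axiom for $\PP$ passes from a ground model of $\ZFC$ to suitable symmetric extensions. The argument descends from the preservation theorems of Larson \cite{Larson} and of K\"onig and Yoshinobu \cite{KY}. The obstacle met in \cite{AK} was that $\PP$ may lose its properness once choice has been restored. We avoid it by forcing with $\PP$ first. For proper $\PP$ choice can then always be restored. For stationary set preserving $\PP$ we have to build a special model, in which the set that cannot be well-ordered carries an ill-founded analogue of a simplified morass.

In the second part we show that many failures of choice yield a stationary set preserving forcing which violates Fodor's lemma on $\omega_1$, and that $\MM$ forbids such forcings. Larson and Shelah \cite{LS}, and Karagila \cite{Fodor}, violate Fodor's lemma in symmetric extensions by shooting many clubs and forgetting how they were indexed. We adapt their idea to generic extensions, by indexing the clubs with a family of ground model sets from which nothing can be chosen. This gives a collection principle at every rank. Goldberg \cite{Goldberg} derives a collection principle, and then measures, from Reinhardt cardinals. We also pass from collection to measures, by a different argument, but in our case the measures contradict $\MM$. What remains is enough splitting of stationary sets to run the coding argument of Foreman, Magidor and Shelah \cite{FMS}.

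\subsection{The basic definitions}
We work in $\ZF$ unless stated otherwise, and our notation is that of \cite{AK}. A forcing is a partial order with a maximum, which we adjoin tacitly when needed, and $q\leq p$ means that $q$ is stronger. As usual, any two members of a filter have a common extension in the filter. Properness is defined with countable elementary submodels of suitable $V_\theta$.\footnote{See \cite{BK} for the reason to prefer $V_\theta$ to the sets $H(\kappa)$ of \cite{AK}. The results we quote from \cite{AK} are unaffected.} We write $\Col(\omega_1,X)$ for $X^{<\omega_1}$, ordered by extension. We write $|X|\leq^*|Y|$ if $X$ is empty or an image of $Y$, and $\aleph^*(X)$ for the least non-zero ordinal which is not an image of $X$.

A forcing is \emph{stationary set preserving} if it forces that every club in $\omega_1^V$ meets every stationary subset of $\omega_1$ from the ground model. Such a forcing keeps $\omega_1$ regular. To verify the property it is enough, given a stationary set $S$ and a condition $p\forces\dot F\colon\check\omega_1\to\check\omega_1$, to find $q\leq p$ and a limit $\delta\in S$ such that $q\forces\dot F``\delta\subseteq\delta$.

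$\FA(\PP)$ says that for every sequence $\tup{D_\alpha\mid\alpha<\omega_1}$ of dense subsets of $\PP$ some filter meets every $D_\alpha$. $\FA^{++}(\PP)$ adds that the filter can be taken to interpret a given $\omega_1$-sequence of names for stationary subsets of $\omega_1$ as stationary sets.

\begin{definition}
$\MM$ states that $\DC_{\omega_1}$ holds and that $\FA(\PP)$ holds for every stationary set preserving $\PP$. $\MM^{++}$ is the same statement with $\FA^{++}(\PP)$.
\end{definition}

Including $\DC_{\omega_1}$ amounts to requiring that $\MM$ extend $\PFA$. One direction is \cite[Proposition~5.2]{AK}, and the other follows from the next lemma. Here $\AC_{\omega_1}$ and $\ACWO$ denote choice for families indexed by $\omega_1$ and by arbitrary ordinals. Each of $\DC_{\omega_1}$ and $\ACWO$ implies $\DC+\AC_{\omega_1}$ (see \cite[Chapter~8]{JechAC}), and $\AC_{\omega_1}$ suffices for Fodor's lemma and for Ulam matrices on $\omega_1$.

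\begin{lemma}[$\DC+\AC_{\omega_1}$]\label{models}
If $S\subseteq\omega_1$ is stationary, $\theta>\omega_1$ and $y\in V_\theta$, then there is a countable $M\prec V_\theta$ with $y\in M$ and $M\cap\omega_1\in S$. Consequently, proper forcings, and in particular $\sigma$-closed forcings, are stationary set preserving.
\end{lemma}
\begin{proof}
Given an $\omega_1$-sequence in $V_\theta$, $\AC_{\omega_1}$ provides another which lists witnesses to all true existential statements about its terms. Repeating this $\omega$ times by $\DC$, we get a well-ordered elementary submodel containing $\omega_1\cup\{y\}$. It has Skolem functions, and for club many $\delta$ the hull of $\delta\cup\{y\}$ meets $\omega_1$ in $\delta$. For the last statement, an $M$-generic condition forces that $M\cap\omega_1$ is closed under every $\dot F\in M$.
\end{proof}

\part{Forcing axioms in symmetric extensions}

\section{Transferring forcing axioms}
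Throughout this part $V$ satisfies $\ZFC$. For symmetric extensions see \cite[Chapter~5]{JechAC}.

\begin{definition}
A \emph{labelled forcing} is a forcing $\QQ$ on which the permutations of $\omega_2$ act by automorphisms, together with sets $a_p\in[\omega_2]^{\leq\aleph_1}$ for $p\in\QQ$ and names $\dot x_i$ for $i<\omega_2$, such that:
\begin{enumerate}
\item $q\leq p$ implies $a_p\subseteq a_q$; $a_{\pi p}=\pi``a_p$; and $\pi p=p$ if $\pi$ fixes $a_p$ pointwise.
\item Every directed subset of $\QQ$ of size at most $\aleph_1$ has a lower bound.
\item For every $i<\omega_2$, the set $\{p\mid i\in a_p\}$ is dense.
\item The $\dot x_i$ name pairwise distinct functions $\omega_2\to\omega_1$, only check names appear in them, and $\pi\dot x_i=\dot x_{\pi i}$.
\end{enumerate}
\end{definition}

Let $G\subseteq\QQ$ be $V$-generic, and let $N$ be the symmetric extension given by supports of size at most $\aleph_1$. Write $x_i=\dot x_i^G$ and $A=\{x_i\mid i<\omega_2\}$, so that $A\in N$. An injection $e\colon a_p\to\omega_2$ extends to a permutation, so $ep$ is well-defined, and so is $e\tau$ for every name $\tau$ supported by $a_p$.

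Every $\omega_1$-sequence of names in $V[G]$ lies in $V$, and a union of $\aleph_1$ supports is a support. Hence $N$ is closed under $\omega_1$-sequences in $V[G]$ and satisfies $\DC_{\omega_1}$. We also need the following instance of Blass's small violations of choice \cite{Blass}.

\begin{lemma}\label{seed}
In $N$, and in every generic extension of $N$, every non-empty set is an image of $(A^{\omega_1})^N\times\eta$ for some ordinal $\eta$.
\end{lemma}
\begin{proof}
Let $\tup{\tau_\xi\mid\xi<\eta}$ list the hereditarily symmetric names, below some rank, which are supported by $\omega_1$. The assignment $(\tup{x_{\pi i}\mid i<\omega_1},\xi)\mapsto(\pi\tau_\xi)^G$ is a function, and its natural name is fixed by all permutations. If the rank is large enough, its range includes any given set of $N$. In a generic extension of $N$, compose with the evaluation of names.
\end{proof}

\begin{theorem}\label{transfer}
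Let $\PP\ast\dot\RR\in N$ be an iteration which forces $\AC$ over $N$.
\begin{enumerate}
\item If $V\models\PFA$ and $\PP\ast\dot\RR$ is proper in $N$, then $N\models\FA(\PP)$.
\item Suppose that $\PP$ is stationary set preserving in $N$ and forces $\dot\RR$ to be so. If $V\models\MM$, then $N\models\FA(\PP)$. If $V\models\MM^{++}$, then $N\models\FA^{++}(\PP)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\tup{D_\alpha,S_\alpha\mid\alpha<\omega_1}$ is a counterexample in $N$. Here $S_\alpha$ is the set of pairs $\tup{u,\beta}$ such that $u\in\PP$ forces $\beta$ into the $\alpha$th stationary set, and it is to be ignored except in the case of $\MM^{++}$. Fix hereditarily symmetric names for these objects, and a condition $p_0\in G$ which forces that they form a counterexample in the symmetric extension, with $a_{p_0}$ supporting them all. Fix also a set of hereditarily symmetric names which is closed under permutations and contains a name for each member of $\PP$.

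A \emph{state} is a pair $\tup{p,\tau}$, where $p\leq p_0$, the name $\tau$ belongs to this set and is supported by $a_p$, and $p\forces\tau\in\dot\PP$. A \emph{morphism} from $\tup{p,\tau}$ to $\tup{p',\tau'}$ is an injection $e\colon a_p\to a_{p'}$ fixing $a_{p_0}$ pointwise such that $p'\leq ep$ and $p'\forces\tau'\leq e\tau$. States and morphisms belong to $V$, and morphisms compose.

A \emph{diagram} consists of a directed preorder $\preceq$ on a subset of $\omega_1$, states $\tup{q_\xi,\tau_\xi}$ indexed by it, and a commuting system of morphisms $e_{\xi\eta}$ for $\xi\preceq\eta$, such that for every $\alpha<\omega_1$:
\begin{itemize}
\item $q_\xi\forces\tau_\xi\in\dot D_\alpha$ for some $\xi$, and
\item the set $\{\beta\mid\exists\xi\ q_\xi\forces\tup{\tau_\xi,\check\beta}\in\dot S_\alpha\}$ is stationary.
\end{itemize}

\begin{claim}\label{nodiagram}
There is no diagram in $V$.
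\end{claim}
\begin{proof}
The direct limit of the sets $a_{q_\xi}$ has size at most $\aleph_1$. So there are injections $e_\xi\colon a_{q_\xi}\to\omega_2$, fixing $a_{p_0}$ pointwise, with $e_\eta\circ e_{\xi\eta}=e_\xi$. The conditions $e_\xi q_\xi$ form a directed set, which has a lower bound $q\leq p_0$. By the symmetry lemma, $q$ forces that the $e_\xi\tau_\xi$ form a directed subset of $\dot\PP$ which meets every $\dot D_\alpha$ and interprets every $\dot S_\alpha$ as a stationary set. The name of this set is supported by $\bigcup_\xi\rng e_\xi$. This contradicts the choice of $p_0$.
\end{proof}

Let $h\ast H\subseteq\PP\ast\dot\RR$ be $V[G]$-generic, and let $W=N[h\ast H]$.

\begin{claim}
There is a diagram in $W$.
\end{claim}
\begin{proof}
Consider all quadruples
\[\tup{p,\ \tau,\ \tup{x_{\pi i}\mid i\in a_p},\ (\pi\tau)^G},\]
where $\tup{p,\tau}$ is a state, $\pi$ fixes $a_{p_0}$ pointwise, and $\pi p\in G$. They form a set in $N$, since the natural name for this set is supported by $a_{p_0}$. Let $Z\in W$ consist of those whose last entry lies in $h$. Put $\tup{p,\tau,\vec x,u}\preceq\tup{p',\tau',\vec x',u'}$ if $\vec x=\vec x'\circ e$ for a morphism $e$. This morphism is unique, as $\vec x'$ is injective, so these morphisms commute.

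To see that $Z$ is directed, take two members as above, given by $\pi$ and $\pi'$. Let $\sigma^G\in h$ extend $u$ and $u'$. Choose $r\in G$ below $\pi p$ and $\pi'p'$ such that $\tup{r,\sigma}$ is a state and $r\forces\sigma\leq\pi\tau,\pi'\tau'$. Then $\tup{r,\sigma,\tup{x_i\mid i\in a_r},\sigma^G}$ lies above both members, via $\pi\restriction a_p$ and $\pi'\restriction a_{p'}$.

Since $h$ meets each $D_\alpha$, some member of $Z$ has $p\forces\tau\in\dot D_\alpha$. Likewise, for each $\beta$ in the interpretation of $S_\alpha$ by $h$, some member has $p\forces\tup{\tau,\check\beta}\in\dot S_\alpha$, and this interpretation is still stationary in $W$. As $W\models\AC$, there is a directed subset of $Z$ of size at most $\aleph_1$ containing such witnesses for all $\alpha$ and $\beta$. Forgetting the last two entries gives a diagram.
\end{proof}

Now $W$ is a model of $\ZFC$ between $V$ and $V[G][h\ast H]$, so it is a generic extension of $V$ by some $\BB\in V$ \cite[Lemma~15.43]{JechST}. In case (2), stationary subsets of $\omega_1$ from $V$ remain stationary in $V[G]$, hence in $N$, and hence in $W$. In case (1), a stationary $S\subseteq[\lambda]^\omega$ from $V$ remains stationary in $V[G]$. So for large $\theta$, every element of $V_\theta^N$ belongs to a countable $M\prec V_\theta^N$ with $M\cap\lambda\in S$. These models lie in $N$, so by properness $S$ is stationary in $W$.

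Passing below a condition, we may therefore assume that $\BB$ is proper in case (1), that it is stationary set preserving in case (2), and that it forces the existence of a diagram. A diagram, together with witnesses for the existential quantifiers in its definition, is coded by a function from $\omega_1$ into $V$. Apart from stationarity, each requirement concerns finitely many values of this function. The forcing axiom in $V$ gives a filter on $\BB$ which decides all the values and, in the case of $\MM^{++}$, interprets the relevant sets as stationary. The decided values form a diagram in $V$, contrary to Claim~\ref{nodiagram}.
\end{proof}

\section{PFA does not imply the Axiom of Choice}
The construction proposed in \cite[\S6]{AK} now goes through.

\begin{proof}[Proof of Theorem A(1)]
Suppose $V\models\PFA$. A condition of $\QQ$ consists of an ordinal $\gamma_p<\omega_2$, a set $a_p\in[\omega_2]^{\leq\aleph_1}$, and functions $x_i^p\colon\gamma_p\to\omega_1$ for $i\in a_p$. The order is extension. This is a labelled forcing.

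Let $\PP$ be proper in $N$. Then $\PP$ preserves $\DC$, and its iteration with the $\sigma$-closed forcing $\Col(\omega_1,(A^{\omega_1})^N)$ is proper \cite[Proposition~4.4, Theorems~4.6 and~4.7]{AK}. The iteration forces $\AC$ by Lemma~\ref{seed}. So $N\models\PFA$ by Theorem~\ref{transfer}.

For $\beta<\omega_2$, let $A_\beta$ be the set of $x\in A$ whose first non-zero value occurs at $\beta$. These sets are disjoint and, by genericity, non-empty. Suppose that a name $\dot f$ with support $E$ names a choice function. Then some $p\in G$ forces that $\dot f$ is a function and that $\dot f(\beta)=\dot x_i$, for some $\beta$ and some $i\notin E$. Let $\pi$ exchange $i$ with another label outside $a_p\cup E$. The conditions $p$ and $\pi p$ are compatible and force different values on $\dot f(\beta)$, a contradiction.
\end{proof}

\section{Neither does Martin's Maximum}
By Theorem B, $\MM$ fails in the last model, whatever we assume about $V$. So we need a more rigid failure of choice. The following forcing borrows its amalgamation from Velleman's simplified morasses \cite{Velleman} and its presentation from Todor\v cevi\'c's $\rho$-functions \cite{Todorcevic}.

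\begin{definition}\label{morass}
A condition $p\in\QQ$ consists of a \emph{height} $\gamma_p<\omega_2$, a set $a_p\in[\omega_2]^{\leq\aleph_1}$, an arbitrary linear order $<$ on $a_p$, ordinals $\rho(s,t)<\gamma_p$ for $s<t$, and functions $x_t\colon\gamma_p\to\omega_1$ for $t\in a_p$. Writing
\[F_\gamma(t)=\{t\}\cup\{s<t\mid\rho(s,t)\leq\gamma\},\]
we require the following for all $\gamma<\gamma_p$ and $t,t'\in a_p$.
\begin{enumerate}
\item[(a)] If $s\in F_\gamma(t)$, then $F_\gamma(s)=\{r\in F_\gamma(t)\mid r\leq s\}$.
\item[(b)] The map $s\mapsto x_s(\gamma)$ is injective on $F_\gamma(t)$.
\item[(c)] If $s\leq t$, then $\{r\in F_\gamma(t)\mid r\geq s\}$ has a least element $m_\gamma(s,t)$. For fixed $s$ and $t$, it takes only finitely many values as $\gamma$ varies.
\item[(d)] No infinite decreasing sequence alternates between $F_\gamma(t)\setminus F_\gamma(t')$ and $F_\gamma(t')\setminus F_\gamma(t)$.
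\end{enumerate}
We let $q\leq p$ if each component of $q$ extends that of $p$, and $F^q_\gamma(t)=F^p_\gamma(t)$ for all $t\in a_p$ and $\gamma<\gamma_p$. Permutations act by relabelling.
\end{definition}

\begin{lemma}\label{amalgam}
Let $t\in a_p$, and let $\pi$ fix each $s<t$ in $a_p$ and move the other members of $a_p$ outside $a_p$. Then $p$ and $\pi p$ have a common extension, of height $\gamma_p+1$, in which $\pi t$ lies above all of $a_p$.
\end{lemma}
\begin{proof}
Let $b=\{s\in a_p\mid s\geq t\}$. Take the union of $p$ and $\pi p$, place $\pi``b$ above $b$, and give the value $\gamma_p$ to $\rho$ on all new pairs. Choose the values $x_s(\gamma_p)$ to be pairwise distinct. The sets $F_{\gamma_p}(s)$ are initial segments, so the requirements hold at the new level.

For $\gamma<\gamma_p$, each $F_\gamma(s)$ is what it was in $p$ or in $\pi p$, which gives (a) and (b). The new instances of (c) and (d) concern some $s\in b$ and $\pi s'\in\pi``b$. For (c), we have $m_\gamma(s,\pi s')=m_\gamma(\pi t,\pi s')$. For (d), an alternating decreasing sequence for $s$ and $\pi s'$ is eventually in $a_p\setminus b$. There $F_\gamma(\pi s')$ agrees with $F_\gamma(s')$, contradicting (d) in $p$.
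\end{proof}

The union of a directed set of at most $\aleph_1$ conditions is a condition. Indeed, $F_\gamma(t)$ and $m_\gamma(s,t)$ never change once they are defined, and $m_\gamma(s,t)=s$ for $\gamma\geq\rho(s,t)$. A first point can always be added to a condition without points, and after that Lemma~\ref{amalgam} lets us add any label and increase the height. The generic functions $x_t$ are distinct by (b). So $\QQ$ is a labelled forcing.

We identify $t$ with $x_t$. Then $A$, with $<$ and $\rho$, is a structure in $N$ which satisfies (a)--(d) for all $\gamma<\omega_2^V$. Clause (d) holds in every outer model as well, since it asserts the well-foundedness of a tree which has a rank function in $V$. Each initial segment $A_{\leq t}$ is canonically well-ordered, because by (b)
\[s\longmapsto\tup{\gamma,x_s(\gamma)},\quad\text{where $\gamma$ is least with }s\in F_\gamma(t),\]
is injective on it. By Lemma~\ref{amalgam} and genericity, every $\omega_1$-sequence from $A$ is strictly bounded by some $t$. It is therefore determined by $t$ and an $\omega_1$-sequence of pairs of ordinals, which lies in $V$. So we may replace $(A^{\omega_1})^N$ by $A$ in Lemma~\ref{seed}.

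\begin{lemma}\label{notwo}
$A$ cannot be well-ordered in $N$.
\end{lemma}
\begin{proof}
Suppose $p$ forces that $\dot f$, which has support $E$, injects $A$ into the ordinals. Extending $p$, we may assume that $E\subseteq a_p$, that some $t\in a_p$ lies above all of $E$, and that $p$ decides $\dot f(\dot x_t)$. Take $\pi$ as in Lemma~\ref{amalgam}. A common extension of $p$ and $\pi p$ forces $\dot f(\dot x_t)=\dot f(\dot x_{\pi t})$.
\end{proof}

The purpose of (c) and (d) is the following dichotomy.

\begin{lemma}\label{dichotomy}
In any generic extension of $N$ in which $\omega_1^V$ is regular, either $\ACWO$ holds, or $A$ is a well-ordered union of countable sets.
\end{lemma}
\begin{proof}
Work in the extension, and let $\kappa=\omega_2^V$. Suppose that $\tup{Z_\xi\mid\xi<\zeta}$ is a family of non-empty sets without a choice function, and fix a surjection $f\colon A\times\eta\to\bigcup_\xi Z_\xi$. Each set
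\[I_\xi=\{t\in A\mid Z_\xi\cap f``(A_{\leq t}\times\eta)=\varnothing\}\]
is a proper initial segment of $A$. These sets cover $A$, since every $A_{\leq t}\times\eta$ is well-ordered.

Suppose first that $\tup{\gamma_n\mid n<\omega}$ is cofinal in $\kappa$. For $\alpha<\omega_1$, let $A^\alpha$ be the set of $s\in A$ with $x_s(\gamma_n)<\alpha$ for all $n$. These sets cover $A$, since $\omega_1$ is regular. The map $s\mapsto\tup{n,x_s(\gamma_n)}$, with $n$ least such that $s\in F_{\gamma_n}(t)$, injects $A^\alpha\cap A_{\leq t}$ into $\omega\times\alpha$. So the sets $A^\alpha\cap I_\xi$ are countable, as required.

Suppose now that $\cf(\kappa)>\omega$. We define a well-ordering of each proper initial segment $I$, uniformly in $I$. Applied to the $I_\xi$, this well-orders $A$. If $A\setminus I$ has a least element $t$, we use the well-ordering of $A_{\leq t}$. So assume that it has none.

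Call $\tup{\gamma,t}$ \emph{tight} if $t\notin I$ and $F_\gamma(t)\setminus I$ has no least element. By the first half of (c), this happens exactly when $F_\gamma(t)\setminus I$ is coinitial in $A\setminus I$. In particular, a tight pair remains tight when $\gamma$ is increased.

There is a tight pair. Otherwise fix $t\notin I$ and let $r_\gamma=\min(F_\gamma(t)\setminus I)$. This sequence is non-increasing and coinitial in $A\setminus I$, so it takes infinitely many values. As $\cf(\kappa)>\omega$, it does so below some $\gamma^*<\kappa$. But $r_\gamma=m_\gamma(r_{\gamma^*},t)$ for $\gamma<\gamma^*$, which contradicts the second half of (c).

If $\tup{\gamma,t}$ and $\tup{\gamma,t'}$ are both tight, then $F_\gamma(t)$ and $F_\gamma(t')$ share a point outside $I$. For otherwise, these sets being well-orderable, we could build a sequence violating (d). By (a), it follows that $F_\gamma(t)\cap I=F_\gamma(t')\cap I$. Call this set $J_\gamma$. It is defined for all large $\gamma<\kappa$, and $I=\bigcup_\gamma J_\gamma$. By (b), the map $s\mapsto\tup{\gamma,x_s(\gamma)}$, with $\gamma$ least such that $s\in J_\gamma$, is injective on $I$.
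\end{proof}

\begin{lemma}[$\ZF$]\label{ccc}
If $\omega_1$ is regular and $Y$ is a well-ordered union of countable sets, then some stationary set preserving forcing well-orders $Y$.
\end{lemma}
\begin{proof}
Write $Y=\bigcup_{\xi<\eta}Y_\xi$, with each $Y_\xi$ countable and non-empty. Force with the finite partial functions $r$ on $\eta\times\omega$ such that $r(\xi,n)\in Y_\xi$. This adds a surjection from $\eta\times\omega$ onto $Y$. It suffices to show that a name for an ordinal below $\omega_1$ has boundedly many possible values, since then every new function $\omega_1\to\omega_1$ is dominated by an old one.

Suppose not. For each possible value $\alpha$, let $d_\alpha$ be the least domain of a condition forcing that value. The $\Delta$-system lemma, applied in $L[\tup{d_\alpha}]$, gives unboundedly many $\alpha$ whose $d_\alpha$ form a $\Delta$-system with root $d$. There are only countably many conditions with domain $d$. So two conditions which force different values, and whose domains meet in $d$, agree on $d$. They are compatible, a contradiction.
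\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Let $\PP$ be stationary set preserving in $N$. In any extension by $\PP$, some stationary set preserving forcing well-orders $A$. If $\ACWO$ holds there, then $\Col(\omega_1,A)$ will do, by Lemma~\ref{models}. Otherwise use Lemmas~\ref{dichotomy} and~\ref{ccc}. Well-ordering $A$ restores $\AC$. Pass below a condition of $\PP$ for which we have a name $\dot\RR$ for such a forcing, and apply Theorem~\ref{transfer}. The resulting filter generates the required filter on $\PP$. So $N$ inherits $\MM$, or $\MM^{++}$, from $V$. By Lemma~\ref{notwo}, $\power(\omega_2)$ cannot be well-ordered in $N$.
\end{proof}

\part{Choice from Martin's Maximum}

\section{Fodor's lemma in generic extensions}
Throughout this part we assume $\ZF+\MM$. A \emph{counterexample to Fodor's lemma} is a function $g\colon\omega_1\to\omega_1$ such that $g(\delta)<\delta$ for every limit $\delta$, and every fibre of $g$ is non-stationary.

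\begin{lemma}\label{fodor}
No stationary set preserving forcing adds a counterexample to Fodor's lemma.
\end{lemma}
\begin{proof}
Suppose that $\PP$ is stationary set preserving and, passing below a condition, forces that $\dot g$ is a counterexample. We may be unable to name in advance a club avoiding each fibre, so we let the filter pick the names.

Let $\PP'$ consist of the triples $\tup{p,u,v}$ with the following properties. First, $p\in\PP$, $u\subseteq\omega_1$ is finite, and $v$ is a finite set of pairs $\tup{\beta,\dot C}$, where $\beta<\omega_1$ and $\dot C\subseteq\PP\times\{\check\alpha\mid\alpha<\omega_1\}$. Second, for each $\tup{\beta,\dot C}\in v$, the condition $p$ forces that $\dot C$ is a club disjoint from $\dot g^{-1}(\beta)$. Third, for each $\zeta\in u$ and each $\dot C$ occurring in $v$, it decides
\[\dot g(\zeta),\qquad\sup(\dot C\cap\zeta),\qquad\min(\dot C\setminus(\zeta+1)),\]
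where $\dot g(\zeta)$ is to be decided even if $v$ is empty. To extend a triple, we extend $p$ and enlarge $u$ and $v$.

Two triples are compatible exactly when their first coordinates are. So the projection onto $\PP$ is a dense embedding, and $\PP'$ is stationary set preserving. By $\MM$, there is a filter on $\PP'$ in which every $\zeta<\omega_1$ occurs in some $u$ and every $\beta<\omega_1$ occurs in some $v$. Let $g^*(\zeta)$ be the value it gives to $\dot g(\zeta)$. Then $g^*$ is regressive on the limit ordinals.

Let $\tup{\beta,\dot C}$ occur in the filter. By directedness, the filter decides all three displayed values for all $\zeta$, and does so consistently. Let $F(\zeta)$ be the third value, and let $\delta$ be a limit ordinal closed under $F$. The value $\xi$ given to $\sup(\dot C\cap\delta)$ cannot be less than $\delta$, since then $\xi<F(\xi)<\delta$. So some condition in the filter forces $\delta\in\dot C$, and $g^*(\delta)\neq\beta$. Thus $g^*$ is a counterexample to Fodor's lemma in $V$, contradicting $\AC_{\omega_1}$.
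\end{proof}

\section{Collection}
\begin{definition}
A set $Y$ is \emph{$X$-small} if $|Y|\leq^*|X|$. A set $X$ is \emph{absorbing} if it has at least two elements and $X^\omega$ is $X$-small. A filter is \emph{$X$-complete} if it is closed under intersections of $X$-small families.
\end{definition}

We use the following consequences of countable choice without comment. If $X$ is absorbing, then $\omega_1$ and $\power(\omega)$ are $X$-small, and the $X$-small sets are closed under subsets, images, countable unions and countable products. So if $Y$ is $X$-small, then so are $[Y]^{\leq\omega}$ and $Y^{<\omega_1}$, and $\power(Y)$ is $\power(X)$-small. The sets $Z^\omega$ for $|Z|\geq2$, $\power(\lambda)$ for infinite $\lambda$, and $\power(X)$ for absorbing $X$, are all absorbing.

\begin{theorem}\label{collection}
Let $X$ be absorbing, let $I$ and $J$ be $X$-small, and let $\tup{A_i\mid i\in I}$ be a family of non-empty subsets of $\power(J)$. Then some $X$-small set $E\subseteq\power(J)$ meets every $A_i$.
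\end{theorem}
\begin{proof}
Suppose not. In particular, $I$ has at least two elements. Let $K=\{\tup{i,b}\mid i\in I,\ b\in A_i\}$. We call its members \emph{nodes}, and we call $i$ the \emph{index} of $\tup{i,b}$. A condition $p\in\PP$ is a pair $\tup{f_p,c_p}$ such that for some $\gamma<\omega_1$:
\begin{itemize}
\item $f_p\colon\gamma+1\to I$, and $f_p(\delta)\in f_p``\delta$ for every limit $\delta\leq\gamma$;
\item $c_p$ assigns to each node $\tup{i,b}$ a closed subset of $\gamma+1$ on which $f_p$ omits the value $i$;
\item the \emph{support} $\{k\in K\mid c_p(k)\neq\varnothing\}$ is countable.
\end{itemize}
Let $q\leq p$ if $f_p\subseteq f_q$ and each $c_p(k)$ is an initial segment of $c_q(k)$.

We can lengthen $f_p$ as far as we like with any constant value. Hence we can raise $\max c_p(k)$ as high as we like, without changing $c_p$ at other nodes. So $\PP$ adds a function $f\colon\omega_1\to I$ and, for each node $\tup{i,b}$, a club disjoint from $f^{-1}(i)$. The function sending $\delta$ to the least $\beta$ with $f(\beta)=f(\delta)$ is then a counterexample to Fodor's lemma. We will contradict Lemma~\ref{fodor} by showing that $\PP$ is stationary set preserving.

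Fix a stationary set $S$ and a condition $p_0\forces\dot F\colon\check\omega_1\to\check\omega_1$. Call a node $k$ \emph{essential} if there are two conditions which differ only in the set they assign to $k$, and which force different values on some $\dot F(\zeta)$.

\begin{claim}\label{freeze}
Let $p\leq p_0$ and $\zeta<\omega_1$, and let $e$ be a finite set of inessential nodes. Then some $q\leq p$ decides $\dot F(\zeta)$ and has $c_q\restriction e=c_p\restriction e$.
\end{claim}
\begin{proof}
Let $r\leq p$ force $\dot F(\zeta)=\eta$, and let $k\in e$. Obtain $r'\leq p$ from $r$ by replacing $c_r(k)$ with $c_p(k)$. Suppose some $r''\leq r'$ forced a different value. Replacing $c_{r''}(k)$ with $c_r(k)$ would give an extension of $r$, so $k$ would be essential. Hence $r'\forces\dot F(\zeta)=\eta$. Repeat this for each member of $e$.
\end{proof}

The next claim uses the separation trick familiar from the Engelking--Kar\l owicz theorem \cite{EK}.

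\begin{claim}
The set of essential nodes is $X$-small.
\end{claim}
\begin{proof}
Suppose that $p$ and $q$ differ only at $k$, and that they force $\dot F(\zeta)=\eta_0$ and $\dot F(\zeta)=\eta_1$ respectively, where $\eta_0\neq\eta_1$. Let $a$ be the union of their supports. Take a countable $d\subseteq J$ such that $\tup{i,b}\mapsto\tup{i,b\cap d}$ is injective on $a$. We call the tuple consisting of $f_p$, $\zeta$, $\eta_0$, $\eta_1$, $d$ and
\[\{\tup{i,\ b\cap d,\ c_p(i,b),\ c_q(i,b)}\mid\tup{i,b}\in a\}\]
a \emph{type} of $k$. The set of all types is $X$-small, so it suffices to show that a type determines its node.

Suppose that $p',q'$ give the same type to a node $k'\neq k$. Let $l$ be in the supports of both $p$ and $q'$. Since the types agree, $c_p(l)=c_{p'}(l)$ and $c_q(l)=c_{q'}(l)$. If $l\neq k$, then $c_p(l)=c_q(l)$, and if $l\neq k'$, then $c_{p'}(l)=c_{q'}(l)$. Either way, $c_p(l)=c_{q'}(l)$. As $f_p=f_{q'}$, the conditions $p$ and $q'$ are compatible. But they force different values on $\dot F(\zeta)$.
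\end{proof}

By our assumption, there is therefore some $i^*\in I$ which is not the index of any essential node. Extend $p_0$ so that $i^*\in\rng f_{p_0}$. By Lemma~\ref{models}, take a countable $M\prec V_\theta$, for a large $\theta$, which contains all these objects and has $\delta=M\cap\omega_1\in S$. Enumerate $\delta$ as $\{\zeta_n\mid n<\omega\}$ and $M\cap K$ as $\{k_n\mid n<\omega\}$. Using Claim~\ref{freeze} in $M$, build a decreasing sequence of conditions $p_n\in M$ such that $p_{n+1}$ decides $\dot F(\zeta_n)$, $\zeta_n\in\dom f_{p_{n+1}}$, and for each $m\leq n$:
\begin{itemize}
\item if $k_m$ is essential, then $\max c_{p_{n+1}}(k_m)>\zeta_n$;
\item if $k_m$ is inessential, then $c_{p_{n+1}}(k_m)=c_{p_n}(k_m)$.
\end{itemize}
In the union of the $p_n$, the set at each inessential node is already closed and bounded below $\delta$, the set at each essential node of $M$ is a club in $\delta$, and all other sets are empty. Give $f$ the value $i^*$ at $\delta$, and add $\delta$ at the essential nodes of $M$. By the choice of $i^*$, the result is a condition. It forces $\dot F``\delta\subseteq\delta$.
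\end{proof}

\begin{corollary}\label{lindenbaum}
Let $X$ be absorbing and $\mu=\aleph^*(X)$.
\begin{enumerate}
\item Every function $X\to\mu$ is bounded. In particular, $\mu$ is regular.
\item Every $(X\times\mu)^\omega$-small set is the union of an increasing sequence $\tup{E_\xi\mid\xi<\mu}$ of $X$-small sets.
\item The club filter on $\mu$ is $X$-complete.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Given $h\colon X\to\mu$, Theorem~\ref{collection} provides prewellorderings $r_y$ of $X$, for $y\in X$, such that each $h(x)$ is less than the length of one of them. Sending $\tup{y,z}$ to the $r_y$-rank of $z$ maps $X\times X$ onto an ordinal which bounds $h$. That ordinal is less than $\mu$.

(2) By (1), $(X\times\mu)^\omega$ is the union of the $X$-small sets $(X\times\xi)^\omega$ for $\xi<\mu$.

(3) Suppose each $B_x\subseteq\mu$, for $x\in X$, contains a club. By Theorem~\ref{collection}, some $(X\times\mu)^\omega$-small set of clubs includes a subset of each $B_x$. By (1) and (2), so does some $X$-small set of clubs. The intersection of the latter is a club, by (1).
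\end{proof}

\section{Measures on Lindenbaum numbers}
Theorem~\ref{collection} yields choice only up to a parameter from $X$, and it tells us nothing about subsets of $\lambda^\omega$ itself. To go further we apply Lemma~\ref{fodor} a second time, shooting the clubs along a Prikry sequence.

\begin{theorem}\label{nomeasure}
If $X$ is absorbing, then there is no $X$-complete non-principal ultrafilter on $\mu=\aleph^*(X)$.
\end{theorem}
\begin{proof}
Suppose $U$ is one. Its Fubini powers $U^k$ are $X$-complete ultrafilters, and ``almost all $u\in\mu^k$'' refers to $U^k$. A \emph{$U$-tree with stem $s$} is a subtree of $\mu^{<\omega}$ which contains $s$, whose members are all comparable with $s$, and in which each $t\supseteq s$ has $U$-many immediate successors. Given sets $Z_k\in U^k$ for $k<\omega$, there is such a tree in which $s^\frown u$ occurs only if $u\in Z_{|u|}$: keep $s^\frown u$ if, for each initial segment $u'$ of $u$ and each $k\geq|u'|$, almost all extensions of $u'$ to length $k$ lie in $Z_k$.

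By Theorem~\ref{collection}, some $(X\times\mu)^\omega$-small set contains a surjection $X\to\alpha+1$ for each $\alpha<\mu$. Write it as $\bigcup_\xi E_\xi$ as in Corollary~\ref{lindenbaum}. Let $K_\alpha$ be the set of surjections $X\to\alpha+1$ in the first $E_\xi$ that contains any. So $K_\alpha$ is non-empty and $X$-small.

For $s\in\mu^{<\omega}$, a \emph{node of $s$} is a pair $\tup{n,b}$ with $n<|s|$ and $b\in K_{s(n)}$. Let $W_s$ consist of the pairs $w=\tup{g_w,c_w}$ such that $g_w\colon\gamma+1\to\omega$ for some $\gamma<\omega_1$, and $c_w$ assigns to each node $\tup{n,b}$ of $s$ a closed subset of $\gamma+1$ on which $g_w$ omits the value $n$, with countable support. We order $W_s$ as in the last proof. It is $X$-small. For $w\in W_t$ and $s\subseteq t$, we obtain $w\restriction s\in W_s$ by discarding the nodes with $n\geq|s|$.

Let $\PP$ consist of the triples $\tup{s,T,w}$, where $T$ is a $U$-tree with stem $s$ and $w\in W_s$. Let $\tup{t,T',w'}\leq\tup{s,T,w}$ if $T'\subseteq T$ and $w'\restriction s\leq w$. This forcing adds a function $g\colon\omega_1\to\omega$ and a club disjoint from each of its fibres. By Lemma~\ref{fodor}, it is enough to prove that $\PP$ is stationary set preserving.

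Fix a condition $p_0$ with stem $s$ which forces $\dot F\colon\check\omega_1\to\check\omega_1$, and for now fix $\zeta<\omega_1$. Say that $w\in W_t$ \emph{favours $\eta$ at $t$} if $\tup{t,T,w}\forces\dot F(\zeta)=\eta$ for some $T$. Members of $W_t$ which favour different values are incompatible. Call $t\supsetneq s$ \emph{bad} if some $w,w'\in W_t$ favour different values at $t$, although $w\restriction s$ and $w'\restriction s$ are compatible.

\begin{claim}\label{bad}
For each $k\geq1$ and almost all $u\in\mu^k$, the sequence $s^\frown u$ is not bad.
\end{claim}
\begin{proof}
If $t$ is bad, then by extending $w$ and $w'$ we obtain a \emph{witness at $t$}, which consists of:
\begin{itemize}
\item $w,w'\in W_t$ with $w\restriction s=w'\restriction s$, favouring values $\eta\neq\eta'$ respectively;
\item a list $\tup{n_j,b_j}$, $j<\omega$, of nodes of $t$ with $n_j\geq|s|$, which includes all such nodes in the supports of $w$ and $w'$;
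\item a countable $d\subseteq X$ on which distinct $b_j$ induce distinct prewellorderings.
\end{itemize}
The \emph{type} of the witness records $w\restriction s$, $\eta$, $\eta'$, $d$, and for each $j$ the number $n_j$ and the prewellordering of $d$ induced by $b_j$. The set of all types, over all $t$, is $X$-small.

Take a second witness at $t$ of the same type, and mark its components with bars. Then $w$ and $\bar w'$ are incompatible and have the same restriction to $s$. So their supports share a node $\tup{n_l,b_l}=\tup{n_j,\bar b_j}$. The functions $b_l$, $\bar b_j$ and $b_j$ induce the same prewellordering of $d$, so $b_l=b_j$. We have shown that $b_j=\bar b_j$ for some $j$.

For a type $\tau$ and $\vec x\in X^\omega$, let $e_t(\tau,\vec x)=\xi$ if some witness at $t$ of type $\tau$ has $b_j(x_j)=\xi$ for all $j$. By the last paragraph, $e_t$ is a partial function. If $t=s^\frown u$ is bad, then its range contains every $\xi\leq\min u$.

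Suppose that $s^\frown u$ is bad for almost all $u\in\mu^k$. By $X$-completeness, for each $\xi<\mu$ there is a pair $\tup{\tau,\vec x}$ such that $e_{s^\frown u}(\tau,\vec x)=\xi$ for almost all $u$. No pair serves two values of $\xi$. So $\mu$ is $X$-small, which is absurd.
\end{proof}

\begin{claim}\label{prikry}
Every $\tup{s,T,w}\leq p_0$ has an extension with stem $s$ which decides $\dot F(\zeta)$.
\end{claim}
\begin{proof}
For $v\leq w$ in $W_s$, say that $t\supseteq s$ \emph{accepts} $\tup{v,\eta}$ if some $w'\in W_t$ with $w'\restriction s=v$ favours $\eta$ at $t$. There is some $k$ such that $s^\frown u$ accepts a pair for almost all $u\in\mu^k$. Otherwise we could shrink $T$ so that none of its members accepts anything, and then no extension would decide $\dot F(\zeta)$.

By $X$-completeness, a single pair $\tup{v,\eta}$ is accepted by $s^\frown u$ for almost all $u\in\mu^k$. The same then holds at every greater length. Shrink $T$ to a $U$-tree $T'$ with stem $s$ and no bad members, in which every member of length at least $|s|+k$ accepts $\tup{v,\eta}$.

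Suppose that $\tup{t,T'',w''}\leq\tup{s,T',v}$ decides $\dot F(\zeta)$, where $|t|>|s|+k$. Since $w''\restriction s\leq v$, and $t$ accepts $\tup{v,\eta}$ and is not bad, the value is $\eta$. So $\tup{s,T',v}\forces\dot F(\zeta)=\eta$.
\end{proof}

Now let $S\subseteq\omega_1$ be stationary, and take a countable $M\prec V_\theta$ containing the relevant objects with $\delta=M\cap\omega_1\in S$. By Claim~\ref{prikry}, build below $p_0$ a decreasing $\omega$-sequence of conditions in $M$, all with stem $s$, which decides $\dot F(\zeta)$ for every $\zeta<\delta$. We can also arrange that $g$ becomes defined on all of $\delta$, and that the set at each node of $s$ in $M$ becomes unbounded in $\delta$. Intersect the trees, put $g(\delta)=|s|$, and add $\delta$ at each of these nodes. This is a condition, and it forces $\dot F``\delta\subseteq\delta$.
\end{proof}

\section{Splitting stationary sets}
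With choice, a sufficiently complete and saturated filter has an atom, by Tarski's splitting argument. That argument needs long sequences of dependent choices. The following lemma replaces it.

\begin{lemma}\label{local}
Let $X$ and $Y$ be absorbing, and let $J$ and $\power(\power(Y))$ be $X$-small. Let $\pi$ be a function on $\power(J)$ which maps every $X$-small set onto a $Y$-small set. Then $Z=\rng\pi$ is $Y$-small.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{collection} to the fibres of $\pi$, with the absorbing set $Z^\omega\times X$. We obtain $F\colon Z^\omega\times X\to\power(J)$ such that $\pi\circ F$ is onto $Z$. It suffices to show that $\rng F$ is $X$-small.

For $x\in X$ and $j\in J$, let $B_{x,j}=\{\vec z\in Z^\omega\mid j\in F(\vec z,x)\}$. The map $\pi$ induces a surjection from $\power(J)^\omega\cong\power(\omega\times J)$ onto $Z^\omega$. So Theorem~\ref{collection}, now applied with $X$, gives an $X$-small $E\subseteq\power(J)$ such that $D=(\pi``E)^\omega$ meets every non-empty set $B_{x,j}\mathbin\triangle B_{x,j'}$. By hypothesis, $D$ is $Y$-small.

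For fixed $x$, each $B_{x,j}$ is determined by its trace on $D$. Therefore
\[F(\vec z,x)=\{j\in J\mid B_{x,j}\cap D\in\mathcal A\},\quad\text{where }\mathcal A=\{B_{x,j}\cap D\mid j\in F(\vec z,x)\}.\]
So $\rng F$ is contained in an image of the $X$-small set $X\times\power(\power(D))$.
\end{proof}

\begin{theorem}\label{split}
Let $\lambda$ be an infinite cardinal, $X=\power^4(\lambda)$ and $\mu=\aleph^*(X)$. Then there is a $\lambda$-sequence of pairwise disjoint stationary subsets of $S=\{\alpha<\mu\mid\cf(\alpha)=\omega\}$.
\end{theorem}
\begin{proof}
Suppose not. Let $Y=\power(\lambda)$, $X_0=\power^3(\lambda)$ and $X_1=(X\times\mu)^\omega$. For $T\subseteq S$, let $[T]$ be its class modulo non-stationary sets, and for $E\subseteq\power(S)$ let $[E]=\{[T]\mid T\in E\}$. We show that $[E]$ is $Y$-small for larger and larger $E$.

Suppose first that $E$ is $X_0$-small. Partition $S$ into the \emph{cells} of $E$, two points lying in the same cell when they belong to the same members of $E$. The set of cells is $X$-small, so by Corollary~\ref{lindenbaum}(3) the union of the non-stationary cells is non-stationary. The stationary cells are well-ordered by their least elements, so there are fewer than $\lambda$ of them. For $T\in E$, the class $[T]$ is determined by the stationary cells contained in $T$. Hence $[E]$ is $Y$-small.

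Suppose next that $E$ is $X$-small, and so is an image of $\power(X_0)$. By the first case and Lemma~\ref{local}, applied with $X_0$ in the role of both $X$ and $J$, the set $[E]$ is $Y$-small.

Suppose now that $E$ is $X_1$-small, and write $E=\bigcup_{\xi<\mu}E_\xi$ as in Corollary~\ref{lindenbaum}(2). We claim that $[E]=[E_\xi]$ for some $\xi$, so that $[E]$ is again $Y$-small. Otherwise new classes appear at $\mu$ many stages. The ordinal $\aleph^*(Y)$ is an image of $\power(Y\times Y)$, so it is less than $\mu$. Then some $[E_\xi]$ maps onto $\aleph^*(Y)$, contrary to the second case.

Finally, Lemma~\ref{local}, applied with $X_1$ and $J=S$, shows that $[\power(S)]$ is $Y$-small.

By Theorem~\ref{collection}, some $X_1$-small set $E\subseteq\power(S)$ meets every class. By the third case, we may take $E$ to be $X$-small. For each class $z$, the set $T_z=\bigcap(E\cap z)$ belongs to $z$, by $X$-completeness. The family of all the $T_z$ is $X_0$-small, and $S$ is stationary, so this family has a stationary cell $T$. Modulo a non-stationary set, every subset of $S$ either contains $T$ or is disjoint from it. So the club filter restricted to $T$ is an $X$-complete non-principal ultrafilter on $\mu$. This contradicts Theorem~\ref{nomeasure}.
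\end{proof}

\section{Well-ordered choice and Kunen's theorem}
The next proof is the coding argument of \cite{FMS}. We give the details, because the usual verification relies on Skolem functions.

\begin{proof}[Proof of Theorem B(1)]
We may assume that $\lambda$ is a cardinal. Take $X$, $\mu$ and disjoint stationary sets $\tup{S_i\mid i<\lambda}$ as in Theorem~\ref{split}. We show that for each non-empty countable $a\subseteq\lambda$ there is $\gamma<\mu$ of cofinality $\omega_1$ such that
\[a=\{i<\lambda\mid S_i\cap\gamma\text{ is stationary in }\gamma\}.\]
Sending $a$ to the least such $\gamma$ then well-orders $[\lambda]^{\leq\omega}$, and hence $\lambda^\omega$.

Partition $\omega_1$ into stationary sets $T_i$, for $i\in a$. Let $\PP$ consist of the continuous increasing functions $p\colon\alpha+1\to\mu$, with $\alpha<\omega_1$, such that $p``T_i\subseteq S_i$ for each $i\in a$. The order is extension, and $\max p$ denotes the last value of $p$.

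Say that $\gamma<\mu$ is \emph{closed} for a dense set $D$ if each $S_i$, for $i\in a$, is unbounded in $\gamma$, and every $p$ with $\max p<\gamma$ has an extension $q\in D$ with $\max q<\gamma$. For each $\xi<\mu$, the conditions with $\max p<\xi$ form an $X$-small set. So by Corollary~\ref{lindenbaum}(1), given $\aleph_1$ dense sets, club many $\gamma$ are closed for all of them.

We prove by induction that $D_\alpha=\{p\mid\alpha\in\dom p\}$ is dense. The successor step is immediate. Let $\alpha\in T_i$ be a limit ordinal and $p\in\PP$. Choose $\gamma\in S_i$ above $\max p$ which is closed for all $D_\beta$ with $\beta<\alpha$. As $\cf(\gamma)=\omega$, $\DC$ gives a decreasing $\omega$-sequence below $p$ which meets each of these sets and whose maxima converge to $\gamma$ from below. Either one of its terms is in $D_\alpha$, or its union has domain $\alpha$ and can be completed with the value $\gamma$.

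To see that $\PP$ is stationary set preserving, let $T$ be stationary and $p\forces\dot F\colon\check\omega_1\to\check\omega_1$. We may assume that $T\subseteq T_i$ for some $i$. Choose $\gamma\in S_i$ above $\max p$ which is closed for all the $D_\alpha$ and, for every $\zeta<\omega_1$, for the set of conditions which decide $\dot F(\zeta)$ or are incompatible with $p$. Take a countable $M\prec V_\theta$ containing $\gamma$ and the other objects, with $\delta=M\cap\omega_1\in T$. Build below $p$ a decreasing $\omega$-sequence of conditions in $M$ which meets $D_\zeta$ and decides $\dot F(\zeta)$ for all $\zeta<\delta$, and whose maxima converge to $\gamma$ from below. Its union, with the value $\gamma$ at $\delta$, forces $\dot F``\delta\subseteq\delta$.

A filter meeting all the $D_\alpha$ yields a continuous increasing function $\omega_1\to\mu$ which maps each $T_i$ into $S_i$. The supremum of its range is as required.
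\end{proof}

\begin{proof}[Proof of Theorem B(2)--(4)]
For (2), we may increase $\lambda$ so that it indexes the family $\tup{A_\xi\mid\xi<\lambda}$. The case $n=0$ is trivial. The case $n=1$ is Theorem~\ref{collection} for the well-orderable set $X=\lambda^\omega$. Suppose the statement holds for some $n\geq1$, and let $A_\xi\subseteq\power(X)$, where $X=\power^n(\lambda)$. Theorem~\ref{collection} gives $F\colon X\to\power(X)$ whose range meets every $A_\xi$. By the induction hypothesis, we can choose from the sets $F^{-1}(A_\xi)$.

For (3), use (2) to choose a surjection $\lambda\to\alpha$ for each non-zero $\alpha<\lambda^+$. It follows as usual that $\lambda^+$ is regular and carries an Ulam matrix, so it is not measurable. Also by (2), the club filter on $\lambda^+$ is $\lambda^+$-complete. So every stationary subset of $\lambda^+$ splits into $\lambda^+$ stationary sets.

This is all that is needed for Woodin's proof of Kunen's theorem (see \cite[\S23]{Kanamori}). Suppose $j$ is a counterexample to (4), with critical point $\kappa$. Restricting $j$, we may assume that $\lambda=\sup_nj^n(\kappa)$. Coding ordinals below $\lambda^+$ by well-orderings of subsets of $\lambda$, we let $j$ act on $\lambda^+$ and on sequences of its subsets. Partition the ordinals of cofinality $\omega$ below $\lambda^+$ into stationary sets $\tup{S_\alpha\mid\alpha<\kappa}$, and let $\tup{S'_\alpha\mid\alpha<j(\kappa)}$ be the image of this partition. The stationary set $S'_\kappa$ contains some $\delta$ which is closed under $j$. Since $\cf(\delta)=\omega$, we have $j(\delta)=\delta$. But $\delta\in S_\alpha$ for some $\alpha<\kappa$, so $\delta\in S'_\alpha\cap S'_\kappa$, a contradiction.
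\end{proof}

\section{Some concluding remarks}
In $\ZFC$, the passage from $\PFA$ to $\MM$ is mostly felt in stationary reflection. Without choice there is a further difference. Proper forcing preserves $\DC$, whereas a stationary set preserving forcing may produce a universe which has no extension to a model of $\ZFC$ with the same $\omega_1$. The forcings of Theorems~\ref{collection} and~\ref{nomeasure} would do exactly that, and Theorem B follows from excluding them.

Theorem A(2) shows that Theorem B(2) cannot be extended to arbitrary families, even for $n=1$. We do not know whether the restriction to finite $n$ is needed. Our induction reduces choice from $\power(X)$ to choice from $X^\omega$, and this gains nothing at $X=\bigcup_{n<\omega}\power^n(\lambda)$.

\begin{question}
Does $\MM$ imply $\ACWO$?
\end{question}

Duncan, Goldberg and Karagila \cite{DGK} prove that if there is a supercompact cardinal, then either all large regular cardinals are $\omega$-J\'onsson, or $\AC$ can be forced by set forcing over each $L(\power^\alpha(\mathrm{Ord}))$. As they note, a regular $\kappa$ is not $\omega$-J\'onsson if its points of cofinality $\omega$ split into $\kappa$ stationary sets. So $\MM$ decides their dichotomy in favour of the second alternative.

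\begin{question}
Suppose that $\MM$ holds and that there is a supercompact cardinal. Can $\AC$ be forced over $V$ itself by set forcing?
\end{question}

Finally, the proof of Lemma~\ref{fodor} uses the forcing axiom in its usual form, for filters on partial orders. The standard argument that it suffices to consider complete Boolean algebras uses choice.

\begin{question}
Does Theorem B remain true if $\MM$ is stated only for complete Boolean algebras?
\end{question}

\begin{thebibliography}{99}
\bibitem{AK} D. Asper\'o and A. Karagila, \emph{Dependent choice, properness, and generic absoluteness}, Rev. Symb. Log. \textbf{14} (2021), 225--249. arXiv:1806.04077.
\bibitem{Blass} A. Blass, \emph{Injectivity, projectivity, and the axiom of choice}, Trans. Amer. Math. Soc. \textbf{255} (1979), 31--59.
\bibitem{BK} C. Bromham and A. Karagila, \emph{Comments on choiceless chain conditions}, arXiv:2608.26230.
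\bibitem{DGK} H. Duncan, G. Goldberg, and A. Karagila, \emph{Large cardinals, small violations of choice}, arXiv:2611.05140.
\bibitem{EK} R. Engelking and M. Kar\l owicz, \emph{Some theorems of set theory and their topological consequences}, Fund. Math. \textbf{57} (1965), 275--285.
\bibitem{FMS} M. Foreman, M. Magidor, and S. Shelah, \emph{Martin's Maximum, saturated ideals, and non-regular ultrafilters. Part I}, Ann. of Math. (2) \textbf{127} (1988), 1--47.
\bibitem{Goldberg} G. Goldberg, \emph{Measurable cardinals and choiceless axioms}, arXiv:2106.05916.
\bibitem{JechAC} T. Jech, \emph{The Axiom of Choice}, North-Holland, 1973.
\bibitem{JechST} T. Jech, \emph{Set Theory}, third millennium ed., Springer, 2003.
\bibitem{Kanamori} A. Kanamori, \emph{The Higher Infinite}, second ed., Springer, 2003.
\bibitem{Fodor} A. Karagila, \emph{Fodor's lemma can fail everywhere}, arXiv:1610.03985.
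\bibitem{KY} B. K\"onig and Y. Yoshinobu, \emph{Fragments of Martin's Maximum in generic extensions}, Math. Log. Q. \textbf{50} (2004), 297--302.
\bibitem{Larson} P. Larson, \emph{Separating stationary reflection principles}, J. Symbolic Logic \textbf{65} (2000), 247--258.
\bibitem{LS} P. Larson and S. Shelah, \emph{Splitting stationary sets from weak forms of Choice}, arXiv:1003.2477.
\bibitem{Schlutzenberg} F. Schlutzenberg, \emph{On the consistency of ZF with an elementary embedding from $V_{\lambda+2}$ into $V_{\lambda+2}$}, arXiv:2006.01077.
\bibitem{Todorcevic} S. Todor\v cevi\'c, \emph{Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.
\bibitem{Velleman} D. Velleman, \emph{Simplified morasses}, J. Symbolic Logic \textbf{49} (1984), 257--271.
\end{thebibliography}
\end{document}
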